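\documentclass{article}

\usepackage{amsmath}
\usepackage{amsfonts}
\usepackage{amssymb}

\newtheorem{defn}{Definition}[section]
\newtheorem{thm}[defn]{Theorem}
\newtheorem{prop}[defn]{Proposition}
\newtheorem{lemma}[defn]{Lemma}
\newtheorem{fact}[defn]{Fact}

\newcommand{\lm}{\longrightarrow}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\done}{\hfill$\square$\vspace{2mm}}

\DeclareMathOperator{\proj}{Proj}
\DeclareMathOperator{\Quot}{Quot}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\coker}{coker}

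\begin{document}

\begin{center}
  \LARGE \textbf{Moduli Spaces of Semistable Sheaves on Quantum $\PP^3$'s are Projective}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that on any quantum $\PP^3$, the semistable sheaves with a given Hilbert polynomial have a projective coarse moduli scheme. The sheaves may have any dimension, and their regularity is bounded independently of the algebra.
\end{abstract}

We work over an algebraically closed field $k$ of arbitrary characteristic.

\section{Introduction}

Artin and Zhang [AZ2] constructed Hilbert schemes for non-commutative projective schemes $\proj R$. In commutative geometry, one of the chief uses of Hilbert schemes is to build projective moduli spaces of semistable sheaves. Doing the same for $\proj R$ requires boundedness theorems, and the classical proofs of these restrict sheaves to a general hyperplane. A linear form in $R$ is rarely normal, so usually there is no hyperplane to restrict to.

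Earlier work deals with surfaces and with algebras that have a large centre. For quantum planes, Nevins and Stafford [NS] constructed projective moduli spaces of torsion-free sheaves. Chan [C] showed that the Hilbert schemes of quantum planes are projective and that their semistable sheaves of dimension one are bounded. Rains [Ra] studies moduli problems on a much wider class of surfaces. When $R$ is finite over its centre, one can appeal to Simpson's theory [S], as Liu does in [Li].

Here we treat the three-dimensional case, assuming nothing about central or normal elements. By a {\em quantum $\PP^3$} we mean $\proj R$, where $R$ is a strongly noetherian Koszul algebra with Hilbert series $(1-t)^{-4}$ which is Auslander regular of global dimension 4 and Cohen-Macaulay. The four-dimensional Sklyanin algebras are examples (see [LS], [ASZ]).

\begin{thm} \label{tmain}
Let $\proj R$ be a quantum $\PP^3$ and let $P$ be the Hilbert polynomial of a non-zero sheaf. The functor of flat families of semistable sheaves with Hilbert polynomial $P$ is corepresented by a projective scheme $M(P)$. The closed points of $M(P)$ are the S-equivalence classes of these sheaves, and the stable sheaves form an open subscheme.
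\end{thm}

The proof rests on one estimate. It does the work of both the boundedness theorem and the Le Potier-Simpson inequality in the commutative theory [HL, chapters~3 and~4]. The terminology is recalled in section~2.

\begin{thm} \label{tbound}
Let $P \in \Q[t]$ have leading term $et^d/d!$, where $e$ is a positive integer and $d \leq 3$, and let $\nu \in \Q$. There is an integer $m_0(P,\nu)$, independent of $R$ and $k$, with the following property. Let $E$ be a pure sheaf of dimension $d$ and multiplicity $e$ on a quantum $\PP^3$. Suppose that $P_E \leq P$ and that all non-zero subsheaves of $E$ have slope at most $\nu$.
\begin{enumerate}
\item If $P_E = P$, then $H^i(E(m)) = 0$ for all $i>0$ and $m \geq m_0$.
\item If $P_E \neq P$, then $\dim H^0(E(m)) < P(m)$ for all $m \geq m_0$.
\end{enumerate}
\end{thm}

Although we cannot restrict a sheaf to a plane, we can define the numbers which ought to be the dimensions of the cohomology groups of the restriction. We do so in two ways. One uses the multiplication maps $H^i(E(m-1)) \otimes R_1 \lm H^i(E(m))$, and the other tilts the category of sheaves twice. Theorem~\ref{tplane} says that the two agree, and this is enough to run an induction like Mumford's [Mu, lecture~14].

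Several of the tools are borrowed. The double tilt is that of Bayer, Macr\`i and Toda [BMT], which builds on Bridgeland [Br] and was compared with quiver representations on the ordinary $\PP^3$ by Macr\`i [Ma]. It needs a Bogomolov inequality. We obtain one from Horrocks' monads [Ho] by truncating according to degree, a device familiar from Eisenbud and Schreyer [ES]. The invariant $\delta$ of section~4 is the one which computes the non-commutative rank of a linear matrix [FR]. The final GIT construction is Simpson's [S].

The argument does not reach quantum $\PP^n$ for $n \geq 4$. There the monads of section~3 have more than three terms, and our proof of the Bogomolov inequality breaks down.

\section{Preliminaries}

From now on $\proj R$ is a quantum $\PP^3$. Modules are graded right modules, $\pi$ is the quotient functor to $\proj R$, and $\cO = \pi R$. A {\em sheaf} is a noetherian object of $\proj R$, and $\cD$ is the bounded derived category of sheaves. For $X \in \cD$ we write $\cH^i(X)$ for its cohomology sheaves, and put $H^i(X) = \Hom(\cO,X[i])$ and $h^i(X) = \dim H^i(X)$.

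\begin{fact} ([Le], [AZ1, theorems~7.4 and~8.1]) \label{fbasic}
The algebra $R$ is an AS-regular domain. The groups $H^i(E(m))$ of a sheaf $E$ are finite dimensional. They vanish if $i>3$, and also if $i>0$ and $m \gg 0$. The numbers $h^i(\cO(m))$ are the same as on $\PP^3$.
\end{fact}

The Koszul resolution of $k$ gives an exact sequence
\begin{equation} \label{ekoszul}
0 \lm \cO(-4) \lm \cO(-3)^4 \lm \cO(-2)^6 \lm \cO(-1)^4 \lm \cO \lm 0 .
\end{equation}
As modules have finite free resolutions, any four consecutive twists of $\cO$ form a full exceptional collection in $\cD$. Applying $\Hom(-,E)$ to twists of (\ref{ekoszul}) also shows the following. If $H^i(E(m)) = 0$ for all $i>0$ and $m \geq m_0$, then $E(m)$ is generated by its sections for all $m \geq m_0+3$.

The Hilbert polynomial of $X \in \cD$ is $P_X(t) = \sum (-1)^i h^i(X(t))$. We compare polynomials by their values at $t \gg 0$. For a non-zero sheaf $E$ write
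\[ P_E(t) = e\,\frac{t^d}{d!} + e'\,\frac{t^{d-1}}{(d-1)!} + \ldots, \qquad e>0 .\]
We call $d$ the {\em dimension}, the integer $e = e(E)$ the {\em multiplicity}, and $\mu(E) = e'/e$ the {\em slope} of $E$. If $d=0$ we set $\mu(E)=0$. A sheaf is {\em pure} if all its non-zero subsheaves have the same dimension. It is {\em torsion-free} if they all have dimension 3.

\begin{defn}
A non-zero sheaf $E$ is {\em semistable} if it is pure and $P_{E'}/e(E') \leq P_E/e(E)$ for all non-zero proper subsheaves $E'$. It is {\em stable} if these inequalities are strict.
\end{defn}
The semistable sheaves with a given value of $P_E/e(E)$ form, together with $0$, an abelian category of finite length whose simple objects are the stable sheaves. Two of them are {\em S-equivalent} if they have the same composition factors.

Let $\Delta f(t) = f(t) - f(t-1)$. We use three integer-valued additive functions on $\cD$:
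\[ \rk X = \Delta^3 P_X, \qquad \deg X = \Delta^2 P_X(-1), \qquad b(X) = \Delta P_X(0) .\]
On $\PP^3$, the number $b(X)$ is the Euler characteristic of the restriction of $X$ to a plane. We have $\deg \cO(m) = m$ and $b(\cO(m)) = \frac{1}{2}(m+1)(m+2)$, as well as
\begin{equation} \label{etwist}
\deg X(1) = \deg X + \rk X, \qquad b(X(-1)) = b(X(-2)) + \deg X .
\end{equation}
A sheaf of positive rank has slope $2 + \deg/\rk$. A sheaf of rank zero has $\deg \geq 0$, with equality exactly when its dimension is at most 1. In that case $b \geq 0$, with equality exactly when its dimension is at most 0.

\begin{fact} \label{fhull}
\begin{enumerate}
\item A torsion-free sheaf $E = \pi M$ embeds in $\hat{E} = \pi M^{**}$ with quotient of dimension at most 1. The embedding extends uniquely to any torsion-free $E' \supseteq E$ with $\dim E'/E \leq 1$.
\item We have $\bigoplus_m H^0(\hat{E}(m)) = M^{**}$, and $\bigoplus_m H^1(\hat{E}(m))$ is finite dimensional.
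\item If $E$ is pure of positive dimension, then $H^0(E(m)) = 0$ for $m \ll 0$.
\end{enumerate}
\end{fact}
These are standard consequences of the Auslander and Cohen-Macaulay conditions [Le] and of local duality [Y]. For (1), the cokernel of $M \lm M^{**}$ has grade at least 2, and extending $M$ by a module of grade at least 2 does not change $M^*$. For (2), the module $M^{**}$ is a second syzygy, so it has depth at least 2 and $\Ext^2(M^{**},R)$ is finite dimensional. For (3), if $M$ is pure of grade less than 3, then $\Ext^3(M,R)$ has grade at least 4 and so is finite dimensional.

We will tilt twice, both times by means of the next lemma.

\begin{lemma} \label{ltilt}
Let $\cC$ be a noetherian heart of a bounded t-structure on $\cD$. Let $\rho,\theta$ be integer-valued additive functions such that, on $\cC$, we have $\rho \geq 0$, and $\theta \geq 0$ whenever $\rho = 0$. Let $\cT$ consist of the objects all of whose quotients with $\rho>0$ have $\theta>0$. Let $\cF$ consist of the objects all of whose non-zero subobjects have $\rho>0$ and $\theta \leq 0$. Then $(\cT,\cF)$ is a torsion pair. If $X^+ \in \cT$ is the torsion part of $X \in \cC$ and $X^- = X/X^+$, then
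\[ \theta(X^+) = \max_{Y \subseteq X} \theta(Y), \qquad \theta(X^-) = \min_{Y \subseteq X} \theta(X/Y) .\]
\end{lemma}
\textbf{Proof.} The class $\cT$ is closed under quotients and extensions and contains the objects with $\rho=0$. Also $\theta \geq 0$ on $\cT$, and $\Hom(\cT,\cF)=0$. Let $X^+$ be a maximal subobject of $X$ lying in $\cT$, so that no non-zero subobject of $X^-$ lies in $\cT$. Suppose some $Y \subseteq X^-$ has $\theta(Y)>0$, and choose one with $\rho(Y)$ least. Since $Y \notin \cT$, it has a quotient with $\rho>0$ and $\theta \leq 0$, and the kernel contradicts the choice of $Y$. Thus $X^- \in \cF$. Finally, any $Y \subseteq X$ satisfies $\theta(Y) \leq \theta(Y \cap X^+) \leq \theta(X^+)$. \done

By [HRS], the extension closure of $\cF[1]$ and $\cT$ is again the heart of a bounded t-structure. We call it the {\em tilt} of $\cC$, and note that $\theta \geq 0$ on it.

From now on, the symbols $\cT,\cF,E^{\pm}$ refer to the case where $\cC$ is the category of sheaves and $(\rho,\theta) = (\rk,\deg)$. We denote the tilt by $\cA$, and put
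\[ \ell^i(X) = \deg H^i_{\cA}(X) \geq 0, \]
where $H^i_{\cA}$ is cohomology with respect to $\cA$. For a sheaf $E$, only $\ell^0(E) = \deg E^+$ and $\ell^1(E) = -\deg E^-$ can be non-zero. They play the role of the cohomology of $E(-1)$ on a general line. Since $R$ is a domain, $\cO(m)$ lies in $\cT$ for $m>0$ and in $\cF$ for $m \leq 0$.

\section{A Bogomolov inequality}

\begin{prop} \label{pbog}
Let $E \in \cF$ have degree $-s$. Then
\[ b(E(-1)) \ \leq\ \sum_{j \geq 1} \ell^1(E(j)) \ \leq\ \tfrac{1}{2}s(s-1) .\]
\end{prop}
\textbf{Proof.} Choose finitely many generators of the module $\bigoplus_m H^1(\hat{E}(m))$. They define an extension
\[ 0 \lm \hat{E} \lm G \lm F^1 \lm 0 \]
in which $F^1$ is a sum of twists of $\cO$ and $H^1(G(m)) = 0$ for all $m$. The module $\bigoplus_m H^0(G(m))$ is finitely generated and has depth at least 3. By the Auslander-Buchsbaum formula [J, theorem~3.2], its projective dimension is at most 1. Hence $\hat{E}$ is isomorphic in $\cD$ to a complex $F = (F^{-1} \lm F^0 \lm F^1)$ of sums of twists of $\cO$.

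Let $X_j$ be the subcomplex of $F(j)$ formed by the summands $\cO(a)$ with $a>0$, and let $Y_j$ be the quotient complex. The terms of $X_j$ lie in $\cA$, so $H^i_{\cA}(X_j) = 0$ unless $-1 \leq i \leq 1$. The terms of $Y_j$ lie in $\cA[-1]$, so $H^{-1}_{\cA}(Y_j) = 0$. Therefore $H^0_{\cA}(X_j)$ embeds in $H^0_{\cA}(\hat{E}(j))$, and
\[ \deg X_j \ \leq\ \ell^0(X_j) \ \leq\ \ell^0(\hat{E}(j)) \ =\ \ell^0(E(j)) .\]
The equality holds because intersecting a subsheaf of $\hat{E}(j)$ with $E(j)$ does not change its degree.

We now sum over $j \leq n$, for $n \gg 0$. A summand $\cO(a)$ of $F^i$ contributes $(-1)^i$ times
\[ \sum_{j \leq n} \max(0,a+j) = b(\cO(a+n-1)) \]
to $\sum_{j \leq n} \deg X_j$, so this sum equals $b(\hat{E}(n-1))$. Since $\ell^0(E(j))=0$ for $j \leq 0$ and $\dim \hat{E}/E \leq 1$, we obtain
\[ b(E(n-1)) \ \leq\ b(\hat{E}(n-1)) \ \leq\ \sum_{j=1}^n \ell^0(E(j)) .\]
By (\ref{etwist}), the left side is $b(E(-1)) + \sum_{j=1}^n \deg E(j)$. As $\deg = \ell^0 - \ell^1$ on sheaves, the first inequality follows.

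Every quotient of $E$ has degree at least $-s$. For $j \geq 1$, every non-zero torsion-free quotient of $E(j)$ therefore has degree at least $j-s$. So $\ell^1(E(j)) \leq \max(0,s-j)$, which gives the second inequality. \done

We can now check that $\cA$ may be tilted again. The proof that it is noetherian is the usual one from [Br] and [BMT].

\begin{lemma} \label{lnoeth}
The category $\cA$ is noetherian. If $X \in \cA$ has degree zero, then $b(X(-1)) = b(X(-2)) \geq 0$.
\end{lemma}
\textbf{Proof.} If $\deg X = 0$, then $\cH^0(X)$ has dimension at most 1 and $\cH^{-1}(X) \in \cF$ has degree zero. The second assertion thus follows from (\ref{etwist}) and proposition~\ref{pbog}.

Let $X_0 \lm X_1 \lm \ldots$ be a chain of epimorphisms in $\cA$. After dropping some terms, we may assume that $\deg X_i$ and $\cH^0(X_i)$ are constant. The kernel $Y_i$ of $X_0 \lm X_i$ then has degree zero, and there is an exact sequence
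\[ 0 \lm \cH^{-1}(Y_i) \lm \cH^{-1}(X_0) \lm \cH^{-1}(X_i) \lm \cH^0(Y_i) \lm 0 .\]
The subsheaves $\cH^{-1}(Y_i)$ increase with $i$, so the image $G$ of the middle map is eventually independent of $i$. From then on, fact~\ref{fhull}(1) identifies the $\cH^{-1}(X_i)$ with an ascending chain of subsheaves of $\hat{G}$. This chain stabilises, and hence so does the original one. \done

\section{Restriction to a virtual plane}

A {\em Kronecker module} $N = (V,W)$ is a pair of finite dimensional vector spaces with a linear map $V \otimes R_1 \lm W$. Define non-negative integers
\[ \delta(N) = \max_{(V',W') \subseteq N} (\dim V' - \dim W'), \qquad \gamma(N) = \delta(N) + \dim W - \dim V ,\]
where the maximum is over submodules. One should think of them as the dimensions of the kernel and cokernel of a general linear form. Each $X \in \cD$ gives Kronecker modules $N^i(X) = (H^i(X(-1)),H^i(X))$, and we set
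\[ g^i(X) = \gamma(N^i(X)) + \delta(N^{i+1}(X)) .\]
From the definitions we have $\sum (-1)^i g^i(X) = b(X)$ and
\begin{equation} \label{ehg}
-g^{i-1}(X) \ \leq\ h^i(X) - h^i(X(-1)) \ \leq\ g^i(X) .
\end{equation}

\begin{thm} \label{tplane}
\begin{enumerate}
\item For any triangle $X' \lm X \lm X''$ in $\cD$ we have $g^i(X) \leq g^i(X') + g^i(X'')$.
\item Let $X \in \cA$ and $\eps \in \{1,2\}$. Then $g^i(X(-\eps)) = 0$ for $i \neq 0,1$, and
\[ g^0(X(-\eps)) = \max_Y b(Y(-\eps)), \qquad g^1(X(-\eps)) = -\min_Z b(Z(-\eps)) ,\]
where $Y$ runs over the subobjects and $Z$ over the quotients of $X$ in $\cA$.
\end{enumerate}
\end{thm}

To prove this, fix $\eps$ and put $\theta(X) = b(X(-\eps))$. By lemma~\ref{lnoeth}, we may tilt $\cA$ with respect to $(\deg,\theta)$ to get a heart $\cB$ on which $\theta \geq 0$. The objects with $\theta = 0$ form a Serre subcategory of $\cB$. On the quotient category, $\theta$ induces an additive function $\lambda$ which is positive on non-zero objects. Let $K^i(X)$ be the image of $H^i_{\cB}(X(\eps))$ in this quotient. The $K^i$ form a cohomological functor. By lemma~\ref{ltilt}, both parts of the theorem hold with $\lambda(K^i(-))$ in place of $g^i$. It is therefore enough to show that
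\begin{equation} \label{eKg}
\lambda(K^i(X)) = g^i(X) \qquad \mbox{for all } X \in \cD .
\end{equation}
We begin with four line bundles.

\begin{lemma} \label{lline}
All the $K^i$ vanish on $\cO(-1)$ and $\cO(-2)$. We have $K^i(\cO)=0$ for $i \neq 0$ and $K^i(\cO(-3)) = 0$ for $i \neq 2$. Moreover $\lambda(K^0(\cO)) = \lambda(K^2(\cO(-3))) = 1$.
\end{lemma}
\textbf{Proof.} Since $\sum (-1)^i \lambda(K^i(X)) = b(X)$, it suffices to show that $K^*(\cO(j-\eps))$ is concentrated in degree 0 for $1 \leq j \leq \eps$, and that $K^*(\cO(-j-\eps))$ is concentrated in degree 2 for $j \geq 0$.

For the first claim we need $\theta(Y) \leq \theta(\cO(j))$ for all subobjects $Y$ of $\cO(j)$ in $\cA$. This is clear for $Y=0$. Otherwise $Y$ is a sheaf in $\cT$, and the kernel of the sheaf map $Y \lm \cO(j)$ lies in $\cF$. So $Y$ is torsion-free and $1 \leq \deg Y \leq j$. If $\deg Y = j$, apply lemma~\ref{lnoeth} to the quotient in $\cA$. The remaining case is $j = \eps = 2$ and $\deg Y = 1$. All subsheaves of $Y$ then have degree at most 1, so $Y(-1) \in \cF$. Also $Y(i) \in \cT$ for $i \geq 0$. The first inequality of proposition~\ref{pbog}, applied to $Y(-1)$, gives $\theta(Y) \leq 0$.

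For the second claim we need $\theta(Y) \leq 0$ for all subobjects $Y$ of $\cO(-j)[1]$. The quotient by $Y$ has the form $F[1]$, where $F \in \cF$ has degree $-s$ with $0 \leq s \leq j$. By proposition~\ref{pbog} and (\ref{etwist}),
\[ \theta(F) \leq \theta(\cO(-s)) \leq \theta(\cO(-j)) .\]
Hence $\theta(Y) = \theta(F) - \theta(\cO(-j)) \leq 0$. \done

\noindent\textbf{Proof of theorem~\ref{tplane}.} We use one half of Beilinson's resolution [Be]. Let $\Omega$ be the kernel of the evaluation map $R_1 \otimes \cO \lm \cO(1)$. By (\ref{ekoszul}) and lemma~\ref{lline}, $K^i(\Omega) \simeq K^{i+2}(\cO(-3))$. So $K^*(\Omega)$ is concentrated in degree 0, where it has $\lambda = 1$.

For a Kronecker module $N = (V,W)$, let $N^{\sharp}$ be the complex
\[ V \otimes R_1 \otimes \cO \lm (W \otimes \cO) \oplus (V \otimes \cO(1)) \]
in degrees $-1$ and $0$, whose components are the structure map of $N$ and minus the evaluation map. It is quasi-isomorphic to its subcomplex $V \otimes \Omega \lm W \otimes \cO$. Applying $K^0$ to the latter gives a map
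\[ x_N : V \otimes K^0(\Omega) \lm W \otimes K^0(\cO) ,\]
natural in $N$, whose source and target are exact functors of $N$. Its kernel is $K^{-1}(N^{\sharp})$, its cokernel is $K^0(N^{\sharp})$, and the other $K^i(N^{\sharp})$ vanish.

Now let $X \in \cD$ and write $N^i = N^i(X)$. The evaluation maps from $H^i(X) \otimes \cO$ and $H^i(X(-1)) \otimes \cO(1)$ to $X[i]$ extend to a morphism $(N^i)^{\sharp} \lm X[i]$. Together these give a morphism
\[ \bigoplus_i (N^i)^{\sharp}[-i] \lm X \]
which induces isomorphisms on $\Ext^*(\cO,-)$ and $\Ext^*(\cO(1),-)$. Since $\cO(-2)$, $\cO(-1)$, $\cO$, $\cO(1)$ is a full exceptional collection, the cone is built from $\cO(-2)$ and $\cO(-1)$, and so is killed by $K^*$. Thus
\begin{equation} \label{esplit}
K^i(X) \simeq \coker x_{N^i} \oplus \ker x_{N^{i+1}} .
\end{equation}
Since $\lambda(\coker x_N) - \lambda(\ker x_N) = \dim W - \dim V$, formula (\ref{eKg}) will follow once we show that $\lambda(\ker x_N) = \delta(N)$ for $N = N^i(X)$.

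For any submodule $N' = (V',W')$ of $N$, the kernel of $x_{N'}$ embeds in that of $x_N$. So $\lambda(\ker x_N) \geq \dim V' - \dim W'$, and we must find a submodule for which equality holds. Truncating $X(\eps)$ with respect to $\cB$ gives a triangle $X' \lm X \lm X''$ with $K^i(X') = 0$ and $K^{i-1}(X'') = 0$. By (\ref{esplit}), the map $x$ is surjective for $N^i(X')$ and injective for $N^i(X'')$. Let $N'=(V',W')$ be the image of $N^i(X')$ in $N$. Then $x_{N'}$ is surjective. Also $x_{N/N'}$ is injective, because $N/N'$ embeds in $N^i(X'')$. Hence $\ker x_N = \ker x_{N'}$, and this has $\lambda = \dim V' - \dim W'$. \done

The numbers $g^i$ do not depend on $\eps$, so the theorem lets us compare consecutive twists.

\begin{lemma} \label{lstep}
Let $E$ be a sheaf.
\begin{enumerate}
\item We have $g^0(E(-1)) \leq g^0(E(-2)) + \ell^0(E)$. If $E \in \cF$, then $g^0(E(-1)) = 0$.
\item If $E \in \cT$, then $g^1(E(-1)) \leq \max(0,\, g^1(E(-2)) - 1)$.
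\end{enumerate}
\end{lemma}
\textbf{Proof.} Since $E^-[1] \in \cA$, we have $g^i(E^-(-\eps)) = 0$ for $i \leq 0$. So $g^0(E(-\eps)) = g^0(E^+(-\eps))$ by theorem~\ref{tplane}(1). Every subobject of $E^+$ in $\cA$ has degree at most $\ell^0(E)$, so part (1) follows from (\ref{etwist}) and theorem~\ref{tplane}(2).

For part (2), suppose that $g^1(E(-1))>0$ and choose a quotient $Z$ of $E$ in $\cA$ with $g^1(E(-1)) = -b(Z(-1))$. By lemma~\ref{lnoeth} we have $\deg Z \geq 1$. Therefore $g^1(E(-2)) \geq -b(Z(-2)) \geq g^1(E(-1)) + 1$. \done

We also need a substitute for Mumford's observation that surjectivity of restriction to a hyperplane persists under twisting.

\begin{lemma} \label{lpersist}
Let $E$ be a sheaf with $E(1) \in \cT$ and $g^1(E(-1)) = 0$. If $\delta(N^1(E)) = 0$, then $\delta(N^1(E(1))) = 0$.
\end{lemma}
\textbf{Proof.} Let $Z$ be the cone of $H^0(E) \otimes \cO \lm E$, and let $S$ and $C$ be the kernel and cokernel of this map. Then $H^0(Z) = 0$ and $N^1(Z(j)) \simeq N^1(E(j))$ for all $j$. It follows that $g^0(Z) = 0$, and that we need only prove $g^0(Z(1)) = 0$. Since all the $g^i$ vanish on $\cO(-1)$, we also have $g^1(Z(-1)) = 0$.

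Let $Y$ be the cone of $S(1)^+[1] \lm Z(1)$. It is an extension of $C(1) \in \cT$ by $S(1)^-[1]$, so it lies in $\cA$. Theorem~\ref{tplane} gives
\begin{align*}
g^0(Y(-1)) & \leq g^0(Z) + g^2(S(1)^+(-1)) = 0, \\
g^1(Y(-2)) & \leq g^1(Z(-1)) + g^3(S(1)^+(-2)) = 0 .
\end{align*}
Thus $b(Y(-1)) \leq 0 \leq b(Y(-2))$. By (\ref{etwist}), this forces $\deg Y = 0$ and $b(Y(-1)) = 0$. By lemma~\ref{lnoeth}, the same two equalities hold for $C(1)$ and for $S(1)^-[1]$.

Consequently $C$ has dimension at most 0, and by theorem~\ref{tplane}(2) all the $g^i$ vanish on its twists. Moreover every quotient of $S(1)$ has non-negative degree, so $S(2) \in \cT$. The triangle $S[1] \lm Z \lm C$ now shows that $g^1(S) = g^0(Z) = 0$ and $g^0(Z(1)) = g^1(S(1))$. The last number is zero by lemma~\ref{lstep}(2), applied to $S(2)$. \done

\section{Proof of the boundedness theorem}

In this section we prove theorem~\ref{tbound}. The first step is a crude bound.

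\begin{prop} \label{pcrude}
Let $E$ be a pure sheaf of multiplicity $e$ whose non-zero subsheaves have slope at most $\nu$. Then $g^0(E(m))$ and $h^0(E(m))$ are bounded above by a function of $e$, $\nu$ and $m$ alone.
\end{prop}
\textbf{Proof.} We treat each dimension $d$ of $E$ in turn.

Suppose $d=3$. A subsheaf of $E(m+1)$ of rank $r$ has degree at most $r(m+\nu-1)$. By lemma~\ref{lstep}(1), $g^0(E(m))$ vanishes for $m \leq 1-\nu$. For larger $m$ it exceeds $g^0(E(m-1))$ by at most $e(m+\nu-1)$.

Suppose $d=2$, so that $E(m+1) \in \cT$. A non-zero subobject $Y$ of $E(m+1)$ in $\cA$ is a sheaf in $\cT$, and fits in an exact sequence
\[ 0 \lm S \lm Y \lm I(m+1) \lm 0 \]
with $S \in \cF$ and $I \subseteq E$. Here $I \neq 0$, since $\cT \cap \cF = 0$. Let $f = e(I)$, so $1 \leq f \leq e$. From $\deg Y \geq 0$ we get $-\deg S \leq f$. Proposition~\ref{pbog} then gives
\[ b(Y(-1)) = b(S(-1)) + f\left(m + \mu(I) - \tfrac{1}{2}\right) \leq f(m+\nu+e) .\]
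By theorem~\ref{tplane}(2), we conclude that $g^0(E(m)) \leq e\max(0,m+\nu+e)$.

In both of these cases, fact~\ref{fhull}(3) and (\ref{ehg}) give $h^0(E(m)) \leq \sum_{j \leq m} g^0(E(j))$, which is a bound of the required kind.

Suppose $d=1$. By lemma~\ref{lnoeth} and theorem~\ref{tplane}(2), we have $g^0(E(m)) = e$ for all $m$. In view of (\ref{ehg}), it suffices to show that $H^0(E(m)) = 0$ when $m < -\nu-e$. A non-zero section of $E(m)$ gives an exact sequence
\[ 0 \lm I \lm \cO \lm C \lm 0 ,\]
where $C \subseteq E(m)$ has dimension 1 and multiplicity $f \leq e$. The sheaf $I$ is torsion-free of rank 1 and degree 0, so $I \in \cF$ and $I(j) \in \cT$ for $j \geq 1$. By lemma~\ref{lstep}(1) and theorem~\ref{tplane}(2), the only non-zero $g^i(I(-1))$ is $g^1(I(-1)) = -b(I(-1)) = f$. Lemma~\ref{lstep}(2) now shows that $g^1(I(j)) = 0$ for $j \geq e$. By (\ref{ehg}), $h^2(I(j))$ is non-decreasing for $j \geq e$, so it is zero there. Hence $H^1(C(e)) = 0$. Also $H^3(C(e)) = 0$, as it is a quotient of $H^3(\cO(e))$. Thus $P_C(e) \geq 0$, and so $-e \leq \mu(C) \leq \nu+m$ as desired.

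Finally, if $d=0$ then all the $g^i(E(m))$ vanish. So the $h^i(E(m))$ are independent of $m$, and $h^0(E(m)) = e$. \done

\noindent\textbf{Proof of theorem~\ref{tbound}.} We pass from a virtual line to a virtual plane and then to the whole space. For $j=1,2,3$ put $P_j = \Delta^{3-j}P$ and $P_{E,j} = \Delta^{3-j}P_E$, and let
\[ u^i_1(m) = \ell^i(E(m+1)), \qquad u^i_2(m) = g^i(E(m)), \qquad u^i_3(m) = h^i(E(m)) .\]
Then $P_{E,j} \leq P_j$ and $P_{E,j}(m) = \sum_i (-1)^i u^i_j(m)$. For $j=2,3$, lemma~\ref{lstep}(1) and (\ref{ehg}) give
\begin{equation} \label{eu}
u^0_j(m) - u^0_j(m-1) \leq u^0_{j-1}(m) .
\end{equation}
We will find integers $m_1 \leq m_2 \leq m_3$, depending only on $P$ and $\nu$, such that for each $j$ the sheaf $E$ satisfies one of the following conditions.
\begin{itemize}
\item[$(A_j)$] $P_{E,j} = P_j$, and for all $m \geq m_j$ we have $E(m+1) \in \cT$ and $u^i_j(m) = 0$ for $i \neq 0$.
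\item[$(B_j)$] $P_{E,j} \neq P_j$, and $u^0_j(m) < P_j(m)$ for all $m \geq m_j$.
\end{itemize}
The case $j=3$ is the theorem, with $m_0 = m_3$.

Consider first $j=1$. If $d \leq 2$, then $(A_1)$ holds with $m_1 = 0$. If $d=3$, then $P_1$ has leading term $et$, and we choose $m_1$ so that
\[ (e-1)\max(0,m+\nu-1) < P_1(m) \qquad \mbox{for } m \geq m_1 .\]
Let $m \geq m_1$. If $E(m+1) \notin \cT$, then $E(m+1)^+$ has rank less than $e$, so $P_{E,1}(m) \leq u^0_1(m) < P_1(m)$. If $E(m+1) \in \cT$, then $u^0_1(m) = P_{E,1}(m)$. Since $P_1 - P_{E,1}$ is a non-negative constant, $(A_1)$ holds when this constant is zero and $(B_1)$ holds otherwise.

Now let $j$ be 2 or 3, and suppose $m_{j-1}$ has been chosen. Let $q$ be a positive integer such that $qP$ takes integer values on $\Z$. By proposition~\ref{pcrude}, there is an integer $L \geq 0$, depending only on $P$ and $\nu$, with
\[ u^0_j(m_{j-1}) - P_j(m_{j-1}) \leq L .\]
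Put $m_j = m_{j-1} + qL + 1$.

If $(B_{j-1})$ holds, then (\ref{eu}) shows that $u^0_j(m) - P_j(m)$ drops by at least $1/q$ at each step beyond $m_{j-1}$. Hence $(B_j)$ holds.

Suppose instead that $(A_{j-1})$ holds. We claim that $u^i_j(m) = 0$ for $i \neq 0,1$ and $m \geq m_{j-1}$, and that
\begin{equation} \label{edrop}
u^1_j(m) \leq \max(0,\, u^1_j(m-1) - 1) \qquad \mbox{for } m > m_{j-1} .
\end{equation}
For $j=2$ this is theorem~\ref{tplane}(2) and lemma~\ref{lstep}(2). For $j=3$ and $i \geq 2$, (\ref{ehg}) shows that $h^i(E(m))$ is non-decreasing for $m \geq m_2$, so it is zero there. Next, for $m > m_2$ we have $\gamma(N^1(E(m))) = 0$, and hence
\[ h^1(E(m-1)) - h^1(E(m)) = \delta(N^1(E(m))) \geq 0 .\]
If this difference vanishes for some $m > m_2$, then by lemma~\ref{lpersist} it vanishes for all larger $m$, which forces $h^1(E(m)) = 0$. This proves the claim.

Since $P_{E,j-1} = P_{j-1}$, the difference $c = P_j - P_{E,j}$ is a non-negative constant. By the claim,
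\[ u^0_j(m) - P_j(m) = u^1_j(m) - c \qquad \mbox{for } m \geq m_{j-1} .\]
In particular $u^1_j(m_{j-1}) \leq L+c$, so (\ref{edrop}) gives $u^1_j(m) \leq \max(0,c-1)$ for $m \geq m_j$. If $c=0$ we obtain $(A_j)$, and if $c>0$ we obtain $(B_j)$. \done

\section{Proof of main theorem}

Let $S$ be a finitely generated commutative $k$-algebra. A {\em flat family} of sheaves over $S$ is an $S$-flat noetherian object of $\proj(R \otimes S)$. The functor in theorem~\ref{tmain} sends $S$ to the set of isomorphism classes of flat families whose closed fibres are semistable with Hilbert polynomial $P$.

The algebra $R$ is strongly noetherian and has a balanced dualising complex [Y], so it satisfies strong $\chi$ [AZ2, proposition~C6.10]. The following results are therefore available.

\begin{fact} \label{ffam}
\begin{enumerate}
\item ([AZ2, theorem~E5.1 and proposition~E5.10]; see also [C, section~3]) Let $F$ be a finitely generated module. The flat quotients of $\pi F$ with Hilbert polynomial $P$ are represented by a scheme $\Quot(F,P)$. It is projective provided that only finitely many Hilbert functions occur among the quotients of $F$ which have Hilbert polynomial $P$ and no non-zero finite dimensional submodule.
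\item ([NS, section~4]) Let $\cE$ be a flat family over $S$ whose closed fibres have no higher cohomology. Then $\cE$ has no higher cohomology, and $H^0(\cE)$ is a finitely generated projective $S$-module whose formation commutes with base change.
\item ([ASZ, theorem~0.1] and noetherian induction) The closed fibres of a finitely generated graded $R \otimes S$-module have only finitely many Hilbert functions.
\end{enumerate}
\end{fact}
By (3), a noetherian object of $\proj(R \otimes S)$ is zero if its closed fibres are. So the family in (2) is generated by its sections if its closed fibres are.

\begin{lemma} \label{lquot}
Let $U$ be a finite dimensional vector space and $m \in \Z$. Then $Q = \Quot(U \otimes R(-m),P)$ is projective. For $n \gg 0$, sending a quotient $E$ to the surjection $U \otimes R_{n-m} \lm H^0(E(n))$ defines a closed immersion of $Q$ into a Grassmannian.
\end{lemma}
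\textbf{Proof.} Let $J$ be the kernel of a surjection $U \otimes \cO(-m) \lm E$ with $P_E = P$. It is torsion-free with a fixed Hilbert polynomial. Its non-zero subsheaves have slope at most $2-m$, because $U \otimes \cO \in \cF$. By theorem~\ref{tbound}(1), there is an $n_0 \geq m$, independent of $J$, such that $J(n)$ has no higher cohomology and is generated by its sections for all $n \geq n_0$.

The modules to be considered in fact~\ref{ffam}(1) are the quotients of $U \otimes R(-m)$ by the submodules $\bigoplus_n H^0(J(n))$. Their Hilbert functions agree with $P$ from $n_0$ on, so there are finitely many of them and $Q$ is projective.

For $n \geq n_0$, fact~\ref{ffam}(2) gives the morphism to the Grassmannian. In any flat family of quotients, the kernel is generated by its sections in degree $n$, so the morphism is a monomorphism. Being proper, it is a closed immersion. \done

\noindent\textbf{Proof of theorem~\ref{tmain}.} Let $d$, $e$ and $\nu$ be the dimension, multiplicity and slope determined by $P$. For $1 \leq f \leq e$ put $P^f = (f/e)P$. Fix $m$ such that $P(m)>0$ and $m \geq m_0(P^f,\nu)+3$ for all $f$. Let $U$ be a vector space of dimension $P(m)$, and let $Q$ be as in lemma~\ref{lquot}. A semistable sheaf $E$ with Hilbert polynomial $P$, together with an isomorphism $U \simeq H^0(E(m))$, gives a point of $Q$.

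For a point $U \otimes \cO(-m) \lm E$ of $Q$ and a subspace $U' \subseteq U$, let $E_{U'}$ be the subsheaf generated by $U'$. Let $w(n)$ be the dimension of the image of $U' \otimes R_{n-m}$ in $H^0(E(n))$. Linearise the action of $SL(U)$ on $Q$ by the $n$-th embedding of lemma~\ref{lquot}. The Hilbert-Mumford criterion for Grassmannians [S, proposition~1.14] says that the point is GIT semistable exactly when
\[ P(m)\,w(n) \geq \dim U' \cdot P(n) \]
for all non-zero proper $U'$, and GIT stable exactly when these inequalities are strict.

Apply fact~\ref{ffam}(3) to the quotient of the universal module by the submodule generated by the tautological subspace, over the product of $Q$ with each Grassmannian of $U$. We find that only finitely many functions $w(n)$, $n \geq n_0$, occur. Each agrees eventually with the corresponding $P_{E_{U'}}$. We may thus fix $n$ so large that the criterion becomes the inequality of polynomials
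\begin{equation} \label{egit}
P(m)\,P_{E_{U'}} \geq \dim U' \cdot P ,
\end{equation}
again with strict inequality for stability.

\vspace{2mm}
{\em Semistable sheaves give GIT semistable points.} Let $E$ be semistable and $U \simeq H^0(E(m))$. Given a non-zero proper $U'$, put $E' = E_{U'}$ and $f = e(E')$. Then $P_{E'} \leq P^f$, and the non-zero subsheaves of $E'$ have slope at most $\nu$. Theorem~\ref{tbound} gives
\[ \dim U' \leq h^0(E'(m)) \leq P^f(m) .\]
If $\dim U' < P^f(m)$, then (\ref{egit}) holds strictly, by comparison of leading coefficients. Otherwise $f<e$, and theorem~\ref{tbound}(2) forces $P_{E'} = P^f$. In that case (\ref{egit}) is an equality and $E$ is not stable. Conversely, if $E$ has a non-zero proper subsheaf $E'$ with $P_{E'} = P^f$, then $U' = H^0(E'(m))$ gives equality in (\ref{egit}), by theorem~\ref{tbound}(1). So the point is GIT semistable, and it is GIT stable exactly when $E$ is stable.

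\vspace{2mm}
{\em GIT semistable points come from semistable sheaves.} Let $U \otimes \cO(-m) \lm E$ be GIT semistable. For a subsheaf $E' \subseteq E$, let $e_d(E')$ be the coefficient of $t^d/d!$ in $P_{E'}$, and let $U'$ be the preimage of $H^0(E'(m))$ in $U$. Then $E_{U'} \subseteq E'$, so (\ref{egit}) gives
\begin{equation} \label{elead}
\dim U' \leq \frac{e_d(E')}{e}\,P(m) .
\end{equation}
Taking $E'=0$, we see that $U \lm H^0(E(m))$ is injective.

Let $T$ be the largest subsheaf of $E$ of dimension less than $d$. A pure sheaf $G$ which is not semistable has a pure quotient of the same dimension with smaller multiplicity and smaller $P_G/e(G)$, namely the quotient by the saturation of a destabilising subsheaf. Starting from $E/T$ and repeating, we reach a semistable quotient $E''$ of $E$, of multiplicity $f$ say, with
\begin{equation} \label{echain}
P_{E''}/f \ \leq\ P_{E/T}/e \ \leq\ P/e .
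\end{equation}
The first inequality is strict unless $E'' = E/T$, and the second is strict unless $T=0$. Applying (\ref{elead}) to the kernel of $E \lm E''$ gives $h^0(E''(m)) \geq P^f(m)$. Now $E''$ satisfies the hypotheses of theorem~\ref{tbound} for $P^f$ and $\nu$, so part (2) of that theorem forces $P_{E''} = P^f$. Both inequalities in (\ref{echain}) are thus equalities, and $E = E''$ is semistable. Finally $h^0(E(m)) = P(m)$, so $U \lm H^0(E(m))$ is an isomorphism.

\vspace{2mm}
{\em The quotient.} Let $M(P)$ be the GIT quotient of the semistable locus $Q^{ss}$ by $SL(U)$. It is projective, and the GIT stable orbits form an open subscheme. Let $\cE$ be a flat family over $S$ of semistable sheaves with Hilbert polynomial $P$. By fact~\ref{ffam}(2), $H^0(\cE(m))$ is locally free of rank $P(m)$. Local bases give local maps to $Q^{ss}$ which differ by the action of $GL(U)$, and so glue to a map $\operatorname{Spec} S \lm M(P)$. Conversely, a natural transformation from our functor to a scheme, evaluated on the universal quotient, gives an invariant morphism from $Q^{ss}$. This factors uniquely through $M(P)$. Hence $M(P)$ corepresents the functor.

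It remains to identify the closed points. Let $E'$ be a subsheaf of a semistable $E$ with $P_{E'}/e(E') = P/e$. The flat family $E' \otimes k[z] + E \otimes zk[z]$ over $k[z]$ has fibre $E' \oplus E/E'$ at $z=0$ and fibre $E$ elsewhere. By induction, $E$ has the same image in $M(P)$ as the direct sum of its stable factors. Since distinct closed orbits have distinct images, we need only show that the orbit of a direct sum $E$ of stable sheaves is closed in $Q^{ss}$.

Let $E_0$ lie in the closure of this orbit, and let $G$ be a stable summand of $E$. Choose a presentation of $G$ by sums of sheaves $\cO(-a)$ with $a \geq m$. It exhibits $\Hom(G,-)$ on $Q^{ss}$ as the fibrewise kernel of a map of vector bundles. Therefore $\dim \Hom(G,E_0) \geq \dim \Hom(G,E)$. So $G$ occurs in the socle of $E_0$, in the category of semistable sheaves, at least as often as it occurs in $E$. Thus $E$ embeds in $E_0$, and as they have the same Hilbert polynomial, $E \simeq E_0$. \done

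\vspace{1cm}
\textbf{\large{References}}

\begin{itemize}
  \item[{[ASZ]}] M. Artin, L. Small, J. Zhang, ``Generic flatness for strongly noetherian algebras'', {\em J. Algebra} \textbf{221} (1999) p.579-610
  \item[{[AZ1]}] M. Artin, J. Zhang, ``Noncommutative projective schemes'', {\em Adv. Math.} \textbf{109} (1994) p.228-87
  \item[{[AZ2]}] M. Artin, J. Zhang, ``Abstract Hilbert schemes'', {\em Algebr. Represent. Theory} \textbf{4} (2001) p.305-94
  \item[{[BMT]}] A. Bayer, E. Macr\`i, Y. Toda, ``Bridgeland stability conditions on threefolds I: Bogomolov-Gieseker type inequalities'', {\em J. Algebraic Geom.} \textbf{23} (2014) p.117-63
  \item[{[Be]}] A. Beilinson, ``Coherent sheaves on $\PP^n$ and problems of linear algebra'', {\em Funct. Anal. Appl.} \textbf{12} (1978) p.214-16
  \item[{[Br]}] T. Bridgeland, ``Stability conditions on K3 surfaces'', {\em Duke Math. J.} \textbf{141} (2008) p.241-91
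  \item[{[C]}] D. Chan, ``Hilbert schemes for quantum planes are projective'', arXiv:0809.3307
  \item[{[ES]}] D. Eisenbud, F.-O. Schreyer, ``Betti numbers of graded modules and cohomology of vector bundles'', {\em J. Amer. Math. Soc.} \textbf{22} (2009) p.859-88
  \item[{[FR]}] M. Fortin, C. Reutenauer, ``Commutative/noncommutative rank of linear matrices and subspaces of matrices of low rank'', {\em S\'em. Lothar. Combin.} \textbf{52} (2004) B52f
  \item[{[HRS]}] D. Happel, I. Reiten, S. Smal\o, ``Tilting in abelian categories and quasitilted algebras'', {\em Mem. Amer. Math. Soc.} \textbf{120} (1996)
  \item[{[Ho]}] G. Horrocks, ``Vector bundles on the punctured spectrum of a local ring'', {\em Proc. London Math. Soc.} \textbf{14} (1964) p.689-713
  \item[{[HL]}] D. Huybrechts, M. Lehn, {\em The geometry of moduli spaces of sheaves}, 2nd edition, Cambridge University Press (2010)
  \item[{[J]}] P. J\o rgensen, ``Non-commutative graded homological identities'', {\em J. London Math. Soc.} \textbf{57} (1998) p.336-50
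  \item[{[Le]}] T. Levasseur, ``Some properties of non-commutative regular graded rings'', {\em Glasgow Math. J.} \textbf{34} (1992) p.277-300
  \item[{[LS]}] T. Levasseur, S. P. Smith, ``Modules over the 4-dimensional Sklyanin algebra'', {\em Bull. Soc. Math. France} \textbf{121} (1993) p.35-90
  \item[{[Li]}] Y.-H. Liu, ``Donaldson-Thomas theory of quantum Fermat quintic threefolds I'', arXiv:1911.07949
  \item[{[Ma]}] E. Macr\`i, ``A generalized Bogomolov-Gieseker inequality for the three-dimensional projective space'', arXiv:1207.4980
  \item[{[Mu]}] D. Mumford, {\em Lectures on curves on an algebraic surface}, Princeton University Press (1966)
  \item[{[NS]}] T. Nevins, J. T. Stafford, ``Sklyanin algebras and Hilbert schemes of points'', {\em Adv. Math.} \textbf{210} (2007) p.405-78
  \item[{[Ra]}] E. Rains, ``The birational geometry of noncommutative surfaces'', arXiv:1907.11301
  \item[{[S]}] C. Simpson, ``Moduli of representations of the fundamental group of a smooth projective variety I'', {\em Publ. Math. IH\'ES} \textbf{79} (1994) p.47-129
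  \item[{[Y]}] A. Yekutieli, ``Dualizing complexes over noncommutative graded algebras'', {\em J. Algebra} \textbf{153} (1992) p.41-84
\end{itemize}

\end{document}
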